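\documentclass[11pt]{article}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\Large Recovering a surface from the symplectic topology\\ of its odd character variety}
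\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
The odd $SU(2)$ character variety of a closed surface of genus $g$ is a monotone symplectic manifold, and its Fukaya category splits according to the eigenvalues of quantum multiplication by $c_1$. For every $g\geq 3$, it is shown that the summand for an eigenvalue of second largest modulus is the Fukaya category of the surface, up to a rescaling and a Clifford factor. The genus $2$ case is a theorem of Smith. It follows that every symplectomorphism of the character variety determines a mapping class of the surface. This gives a left inverse, up to a finite kernel, to the homomorphism whose injectivity was proved by Daemi and Scaduto. The main technical result characterizes the Fukaya category of a closed surface by a configuration of spherical objects and the dimension of its Hochschild cohomology.
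\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g$. Its \emph{odd character variety}
\[
M_g=\big\{(A_1,B_1,\dots,A_g,B_g)\in SU(2)^{2g} \;\big|\; [A_1,B_1]\cdots[A_g,B_g]=-1\big\}/SO(3)
\]
is a closed, simply connected, monotone symplectic manifold of dimension $6g-6$. It is also the moduli space of stable rank $2$ bundles with fixed odd determinant. A finite extension
\begin{equation}\label{eq:ext}
1\to H^1(\Sigma_g;\Z/2)\to \widehat\Gamma_g\to \Mod(\Sigma_g)\to 1
\end{equation}
of the mapping class group acts on $M_g$, giving a homomorphism $\rho_g:\widehat\Gamma_g\to\pi_0\Symp(M_g)$. Dostoglou and Salamon \cite{DoS} asked whether $\rho_g$ is injective. Smith \cite{Sm} proved that it is for $g=2$. Daemi and Scaduto proved it for all $g\geq 2$ in \cite{DS1}, and treated traceless character varieties of punctured surfaces in \cite{DS2}.

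Injectivity gives no information about symplectomorphisms or Lagrangians that do not come from the surface. In this paper we recover the Fukaya category of $\Sigma_g$ from the symplectic manifold $M_g$, in a way that is natural for all symplectomorphisms.

\subsubsection*{The Fukaya category of $M_g$}

We work with $\Z/2$-graded $A_\infty$ categories over the complex Novikov field $\kk$, and write $D^\pi$ for the split-closed triangulated envelope. The monotone Fukaya category of $M_g$ has a summand $\cF(M_g;\lambda)$ for each eigenvalue $\lambda$ of quantum multiplication by $c_1$. By work of Mu\~noz \cite{Mu1,Mu2}, the eigenvalues are
\[
\pm 8(g-1),\quad \pm 8(g-2)\sqrt{-1},\quad \pm 8(g-3),\quad \dots,\quad 0 .
\]
Let $\cF(\Sigma_g)$ be the Fukaya category of the surface, as defined in \cite{AS}. A \emph{rescaling} of an $A_\infty$ category replaces each operation $m_k$ by $\epsilon^{k-2}m_k$, for a fixed $\epsilon\in\kk^\times$. Rescaling changes neither the associated triangulated category nor the group of autoequivalences. Write $Cl_g$ for the Clifford algebra on $g$ odd generators.

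\begin{theorem}\label{thm:fukaya}
Let $g\geq 3$ and $\lambda=\pm 8(g-2)\sqrt{-1}$. Up to rescaling, there is a quasi-equivalence
\[
D^\pi\big(\cF(M_g;\lambda)\otimes Cl_g\big)\;\simeq\; D^\pi\cF(\Sigma_g).
\]
\end{theorem}

For even $g$ the Clifford factor is Morita trivial and can be dropped. For odd $g$ it is needed, because $M_g$ and $\Sigma_g$ then have complex dimensions of different parity.

The case $g=2$ is due to Smith \cite{Sm}, whose proof uses the description of $M_2$ as an intersection of two quadrics. In higher genus the summands are expected to be related to the symmetric products of $\Sigma_g$; see \cite{Mu3,Sm,BGM2}. Theorem \ref{thm:fukaya} confirms this for the first symmetric product in every genus. It is a symplectic counterpart of the theorem that the derived category of a curve embeds in that of its moduli space of bundles \cite{FK,N}.

\subsubsection*{The symplectic mapping class group of $M_g$}

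\begin{theorem}\label{thm:retract}
For $g\geq 3$ there is a homomorphism
\[
\Theta:\pi_0\Symp(M_g)\to\Mod(\Sigma_g)
\]
such that $\Theta\circ\rho_g$ is the projection in \eqref{eq:ext}.
\end{theorem}

Thus the mapping class group is a quotient of the whole symplectic mapping class group, and is a retract of it up to the finite group $H^1(\Sigma_g;\Z/2)$. We do not determine the kernel of $\Theta$. Surjectivity of $\rho_g$, which remains open, is equivalent to this kernel being $H^1(\Sigma_g;\Z/2)$. Several consequences that surjectivity would have now hold unconditionally.

\begin{corollary}\label{cor:group}
Let $g\geq 3$.
\begin{enumerate}
\item[(i)] The image of $\rho_g$ is undistorted in any finitely generated subgroup that contains it.
\item[(ii)] If $\rho_g(f)$ and $\rho_g(f')$ are conjugate in $\pi_0\Symp(M_g)$, then $f$ and $f'$ have conjugate images in $\Mod(\Sigma_g)$.
\item[(iii)] $H^*(\Mod(\Sigma_g);\Q)$ is a retract of the ring $H^*(B\Symp(M_g);\Q)$.
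\item[(iv)] The space of homogeneous quasimorphisms on $\pi_0\Symp(M_g)$ is infinite-dimensional.
\end{enumerate}
\end{corollary}

\subsubsection*{Intersections of Lagrangians}

Attaching a $2$-handle along a non-separating curve $\gamma$ gives a compression body, whose character variety is a Lagrangian $K_\gamma\subset M_{g-1}^-\times M_g$; see \S\ref{sec:spherical}. As in \cite{DS2}, let $\mathfrak n$ denote the least number of intersection points of two Lagrangians that have been made transverse by a Hamiltonian isotopy. Write $i(\cdot,\cdot)$ for the geometric intersection number in $\Sigma_g$.

\begin{theorem}\label{thm:int}
Let $g\geq 3$, let $\phi$ be any symplectomorphism of $M_g$, and let $\gamma,\delta$ be non-separating curves such that $\Theta(\phi)\gamma$ and $\delta$ are linearly independent in homology. Then
\[
\mathfrak n\big((1\times\phi)K_\gamma,\,K_\delta\big)\;\geq\; i\big(\Theta(\phi)\gamma,\,\delta\big).
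\]
\end{theorem}

\subsubsection*{Recognizing the Fukaya category of a surface}

The proofs use no geometric functor between $\Sigma_g$ and $M_g$. They rest instead on an intrinsic characterization of $D^\pi\cF(\Sigma_g)$.

Write $\Hom$ and $\End$ for the total cohomology of morphism complexes. A \emph{trace} of parity $d$ on a category with finite-dimensional $\Hom$ spaces is a family of linear maps $\tr:\End(Y)\to\kk$, supported in degree $d$, for which $\tr(uv)$ is a graded symmetric perfect pairing. A \emph{cycle of length $n$} is a family of objects $S_i$, $i\in\Z/n$, such that $\Hom(S_i,S_j)$ has dimension $2$ if $j=i$, dimension $1$ if $j=i\pm1$, and is zero otherwise.

\begin{theorem}\label{thm:recog}
Let $g\geq 3$, and let $\cC$ be a split-closed triangulated $A_\infty$ category with an odd trace. Suppose that $\cC$ is split-generated by a cycle of length $2g+1$, and that
\[
\dim HH^{\rm even}(\cC)=2,\qquad \dim HH^{\rm odd}(\cC)=2g.
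\]
Then $\cC$ is quasi-equivalent to a rescaling of $D^\pi\cF(\Sigma_g)$.
\end{theorem}

No higher products need to be computed in order to apply this theorem. We verify its hypotheses for a summand of the Fukaya category of $M_{g-1}^-\times M_g$, using the exact triangle for fibered Dehn twists and the known quantum cohomology.

\subsubsection*{Relation to earlier work}

Seidel \cite{Se2} and Efimov \cite{E} described $\cF(\Sigma_g)$ as a deformation of an exterior algebra, and classified the deformation using Kontsevich formality and finite determinacy. We follow this scheme. They find the leading terms of the deformation by counting polygons on the surface; the new point in Theorem \ref{thm:recog} is that these terms are forced.

Resolving the diagonal by means of a relation among Dehn twists is an argument of Smith \cite[\S3]{Sm}, which builds on \cite{Se1,AbS}. Restricting to a one-dimensional top eigenspace is modeled on Kronheimer and Mrowka's construction of sutured instanton homology \cite{KM}. The passage from autoequivalences to mapping classes is a theorem of Auroux and Smith \cite{AS}. For splittings of other symplectic monodromy homomorphisms, see \cite{KSW}.

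\subsubsection*{Outline}

Theorem \ref{thm:recog} is proved in \S\ref{sec:recog}, which is purely algebraic. The results we need from Floer theory are collected in \S\ref{sec:background}. In \S\ref{sec:spherical} we construct spherical objects from compression bodies and verify the hypotheses of Theorem \ref{thm:recog}. The remaining results are proved in \S\ref{sec:proofs}.

\section{Recognizing the Fukaya category of a surface}\label{sec:recog}

Let $g\geq3$ and $n=2g+1$. View $\Sigma_g$ as the double cover of the sphere branched at $\infty$ and the $n$th roots of unity. The preimages of the sides of the regular $n$-gon are simple closed curves
\begin{equation}\label{eq:cycle}
c_i\subset \Sigma_g,\qquad i\in\Z/n .
\end{equation}
Consecutive curves meet once, and all other pairs are disjoint and have connected complement. The curves $c_1,\dots,c_{2g}$ form a chain.

The category $D^\pi\cF(\Sigma_g)$ has an odd trace given by Poincar\'e duality. By \cite[\S2]{AS}, it is split-generated by such a chain, and its Hochschild cohomology is $H^*(\Sigma_g;\kk)$. So it satisfies the hypotheses of Theorem \ref{thm:recog}. It therefore suffices to show that those hypotheses determine $\cC$ up to rescaling.

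\subsection{A generator whose endomorphisms form an exterior algebra}

Replace $\cC$ by its dg category of perfect modules, so that $d(uv)=(du)v+(-1)^{|u|}u\,dv$. Because the trace is odd, $\tr(uv)=\tr(vu)$ with no sign.

The generators of $\Hom(S_{i+1},S_i)$ and $\Hom(S_i,S_{i+1})$ have opposite parities. As $n$ is odd, we may reverse the cyclic order if necessary so that the parities of the former have even sum. We may then shift the $S_i$ so that each of them is even. Choose even cocycles $b_i:S_{i+1}\to S_i$ and odd cocycles $a_i:S_i\to S_{i+1}$ with $\tr(b_ia_i)=1$.

Set $S=\bigoplus S_i$, $a=\sum a_i$ and $b=\sum b_i$. A morphism has \emph{weight} $r$ if it raises the index $i$ by $r$. The cocycles $a^2$ and $b^2$ are exact because the $S_i$ form a cycle. Each component of $ba-ab$ is odd and has trace zero, so it is exact too. Choose $h$ even of weight $0$, and $k,l$ odd of weights $2,-2$, with
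\[
dh=ba-ab,\qquad dk=a^2,\qquad dl=b^2 .
\]
Then $P=ah-ha+bk-kb$ is a cocycle of weight $1$.

\begin{lemma}\label{lem:P}
The homotopy $h$ can be chosen so that $P$ is exact.
\end{lemma}

\begin{proof}
Write $[P]=\sum\kappa_i[a_i]$. The morphism $Q=hb+bh-la-al$ is also a cocycle, and expanding gives
\begin{align*}
bP+Pb+Qa-aQ&=(ba-ab)h+h(ba-ab)+(b^2k-la^2)+(a^2l-kb^2)\\
&=d(h^2+lk+kl).
\end{align*}
Taking traces, we get $2\sum\kappa_i=0$. Adding $\sum\tau_i1_{S_i}$ to $h$ changes $\kappa_i$ by $\tau_i-\tau_{i+1}$, so all the $\kappa_i$ can be made zero.
\end{proof}

Let $L_i=\Cone(b_i)$ and $L=\bigoplus L_i$. The cones come with even morphisms $j:S_i\to L_i$, $t:L_i\to S_i$ and odd morphisms $s:S_{i+1}\to L_i$, $p:L_i\to S_{i+1}$. These satisfy
\begin{gather*}
tj=1,\qquad ps=1,\qquad pj=0,\qquad ts=0,\qquad jt+sp=1,\\
dj=0,\qquad dp=0,\qquad ds=jb,\qquad dt=-bp .
\end{gather*}
Define odd cocycles of weight $1$ on $L$ by
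\[
\xi=jp,\qquad \eta=jat-sap+jhp .
\]
Direct computation gives
\begin{equation}\label{eq:exterior}
\xi^2=0,\qquad \eta\xi=-\xi\eta=jap,\qquad \eta^2=jPp+d(jkt-skp).
\end{equation}
By Lemma \ref{lem:P} we may assume that $\eta^2$ is exact.

Let $V$ be a three-dimensional vector space on which the group $G$ of $n$th roots of unity acts with weights $1,1,-2$. Let $\cA$ be the graded category with object set $\Z/n$ in which the morphisms from $i$ to $i'$ are the weight $i'-i$ part of the exterior algebra $\Lambda V$.

\begin{prop}\label{prop:exterior}
The objects $L_i$ split-generate $\cC$, and the cohomology of the full subcategory on them is isomorphic to $\cA$.
\end{prop}

\begin{proof}
By the octahedral axiom, the cone of $\xi:L_i\to L_{i+1}$ is a shift of $\Cone(b_ib_{i+1})\cong S_i\oplus S_{i+2}[1]$. This proves the first claim.

The long exact sequence of the cone shows that $\Hom(S_{i-2},L_i)=0$, that $\Hom(S_{i-1},L_i)$ is spanned by the odd class $ja$, that $\Hom(S_i,L_i)$ is spanned by the even class $j$, and that $\Hom(S_{i+1},L_i)$ is one-dimensional. Composition with $b$ kills $ja$ by parity, and kills $j$ because $jb=ds$. The long exact sequence in the other variable now gives
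\[
\dim\End(L_i)=2,\qquad \Hom(L_i,L_{i+1})=\langle\xi,\eta\rangle,\qquad \Hom(L_i,L_{i+2})=\langle \eta\xi\rangle .
\]
There are no morphisms between objects at cyclic distance at least $3$.

A basis for all morphisms is therefore given by the components of $1,\xi,\eta,\eta\xi$, together with their duals under the trace. The basis elements other than identities have weights $2,1,0,-1,-2$, with respective parities even, odd, odd, even, odd.

The multiplication is determined by the traces of triple products of these elements. Such a trace vanishes unless the total parity is odd and the total weight is $0$ modulo $n$. Since $n\geq7$, the three weights must be $0,0,0$ or a permutation of $1,1,-2$. In the first case the product is zero: the square of an odd endomorphism of $L_i$ is a scalar, and it annihilates $\Hom(L_i,L_{i+2})$, which is purely even. In the second case the trace is determined by \eqref{eq:exterior} and cyclic symmetry. The category $\cA$, with the trace given by projection to $\Lambda^3V$, has the same description.
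\end{proof}

\subsection{Higher products and polyvector fields}

Let $R=\kk[[x,y,z]]$ be the ring of formal functions on $V$, with maximal ideal $\fm$. Let $\mathfrak t=R\otimes\Lambda V$ be the Lie algebra of formal polyvector fields. Kontsevich's formality theorem \cite{Ko}, in the form used in \cite[\S\S2--3]{Se2} and \cite{E}, gives a $GL(V)$-equivariant $L_\infty$ quasi-isomorphism
\[
\mathcal U:\mathfrak t\to CC^*(\Lambda V,\Lambda V).
\]
Its $k$th term sends fields whose coefficients have degrees $d_1,\dots,d_k$ to a Hochschild cochain of length $2+\sum(d_i-2)$. Filtering by length, one obtains the following.
\begin{itemize}
\item Up to equivariant isomorphism, every $G$-invariant minimal $A_\infty$ structure on $\Lambda V$ is induced by an invariant element $W+\pi$ with $[W+\pi,W+\pi]=0$. Here $W\in\fm^3$, and $\pi$ is a bivector field with coefficients in $\fm^3$. In the induced structure $m_3=\mathcal U^1(W_3+\pi_3)$, where subscripts denote homogeneous parts.
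\item The isomorphism class is unchanged by equivariant changes of coordinates. It is also unchanged by adding $[W,\vartheta]$ to $\pi$, where $\vartheta$ is an invariant trivector field with coefficient in $\fm^2$.
\item The invariant Hochschild cohomology of this structure is $\mathbb H=H(\mathfrak t^G,[W+\pi,\,\cdot\,])$, graded by the parity of the polyvector degree.
\end{itemize}
A $G$-invariant $A_\infty$ structure on $\Lambda V$ induces one on $\cA$.

\begin{prop}\label{prop:MC}
The full subcategory on the $L_i$ is quasi-isomorphic to $\cA$, with the structure induced by some $W+\pi$ as above. Moreover $\mathbb H^{\rm odd}=0$, $\dim\mathbb H^{\rm even}=2$, and $W_3\neq0$.
\end{prop}

\begin{proof}
The cyclic permutation of the objects of $\cA$ decomposes its Hochschild complex into eigenspaces
\[
CC^*(\cA,\cA)=\bigoplus_{\gamma\in G}CC^*(\Lambda V,\Lambda V_\gamma)^G,
\]
where $\Lambda V_\gamma$ is the diagonal bimodule twisted by $\gamma$. By Koszul duality, the cohomology of $CC^*(\Lambda V,\Lambda V_\gamma)$ is that of $R\otimes\Lambda V$, with differential the exterior product with the vector field $v\mapsto v-\gamma v$. For $\gamma\neq1$ the map $1-\gamma$ is invertible, as $n$ is odd. The cohomology is then $\Lambda^3V$, which is one-dimensional, invariant, odd and of length zero.

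Take a minimal model $(\cA,m_k)$ for the subcategory. If $m_3,\dots,m_{k-1}$ are invariant under the cyclic permutation, then so is the Hochschild coboundary of $m_k$. The non-invariant part of $m_k$ is thus a cocycle of positive length. It is therefore a coboundary, and a formal diffeomorphism removes it. By induction we can make all the $m_k$ invariant, so that they come from some $W+\pi$.

The eigenspace decomposition now persists for the deformed Hochschild differential. By the length spectral sequence, each of the $2g$ summands with $\gamma\neq 1$ contributes exactly one odd class to $HH^*(\cC)$. The remaining summand contributes $\mathbb H$, and its dimensions follow from the hypothesis.

It remains to prove that $W_3\neq 0$. The cocycle $bl-lb$ has weight $-3$, so it equals $dr$ for some $r$. Then
\[
\zeta=sbt-jlt+slp-jrp
\]
is an odd cocycle of weight $-2$ on $L$, and
\[
\xi\zeta+\zeta\xi=jbt+sbp=d(st),\qquad \xi\,st+st\,\xi=jt+sp=1 .
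\]
Hence the odd element $\beta=x\,\xi+z\,\zeta-xz\,st$ satisfies $d\beta+\beta^2\equiv-x^2z\cdot1$ modulo $z^2$. Push $\beta$ forward along an $A_\infty$ quasi-isomorphism to the minimal model. The result $\beta'$ has linear part $x[\xi]+z[\zeta]$, and
\[
m_2(\beta',\beta')+m_3(\beta',\beta',\beta')\equiv\pm x^2z\cdot 1 \pmod{(z^2)+\fm^4}.
\]
The coefficients of $\beta'$ are odd, so the $m_2$ term has no component along the identities. Therefore $m_3$ has a nonzero component $V^{\otimes3}\to\Lambda^0V$. By $GL(V)$-equivariance, $\mathcal U^1(\pi_3)$ lowers the exterior degree by exactly $1$. So this component comes from $W_3$.
\end{proof}

\subsection{The normal form}

As $n\geq7$, there are no invariant polynomials of degree $1$ or $2$, and no invariant constant vector fields. Every invariant cubic is $z$ times a quadratic form in $x,y$. Thus $W_3=z\,q(x,y)$ with $q\neq0$.

\begin{lemma}\label{lem:pi}
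We may assume that $\pi=0$.
\end{lemma}

\begin{proof}
Use the invariant volume form to regard $\pi$ as a $1$-form. The equation $[W,\pi]=0$ becomes $\pi\wedge dW=0$, and the bivector fields $[W,\vartheta]$ become the multiples of $dW$. It suffices to show that $\pi=u\,dW$ for some $u\in R$. Indeed, such a $u$ is invariant, and it vanishes at the origin because $dW$ has order $2$; hence $u\in\fm^3$.

If the partial derivatives of $W$ have no common factor, the claim follows from unique factorization in $R$. Suppose that an irreducible $\varphi$ divides them all. In characteristic zero, $W$ lies in the radical of its Jacobian ideal. So $\varphi$ divides $W$, and differentiating shows that $\varphi^2$ does.

Write $W=\varphi^2\psi$. Since $W_3=zq$, the linear part of $\psi$ is a nonzero multiple of $z$, and that of $\varphi$ is a nonzero form in $x,y$. The ideal $(\varphi)$ is $G$-invariant, so after averaging we may take $\varphi$, and hence $\psi$, to be eigenvectors for $G$. An equivariant change of coordinates then gives $W=x^2z$. The equation $[W,\pi]=0$ now says that
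\[
\pi=v\,E\wedge\partial_y,\qquad E=x\partial_x-2z\partial_z,\qquad v\in R .
\]
The vector field $v\,\partial_y=\pm x^{-1}[\pi,x]$ is invariant and preserves both $W$ and $\pi$. Because $\mathbb H^{\rm odd}=0$, it equals $[\pi,f]+[W,\sigma]$ for some function $f$ and bivector field $\sigma$. The second term is divisible by $x$. Comparing coefficients of $\partial_y$ gives $v\equiv\pm v\,E(f)$ modulo $x$. As $E(f)\in\fm$, we conclude that $x$ divides $v$. So $\pi$ is a multiple of $dW=x(2z\,dx+x\,dz)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:recog}]
Let $J$ be the Jacobian ideal of $W$, and let $\Jac=R/J$. With $\pi=0$, the ring $\Jac^G$ is a summand of $\mathbb H^{\rm even}$, so its dimension is at most $2$. Since $\Jac$ is a finite module over $\Jac^G$, the critical point of $W$ is isolated. The socle of $\Jac$ is then one-dimensional and is spanned by the Hessian determinant $H$, which is invariant. It follows that
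\begin{equation}\label{eq:socle}
\fm^G=J^G+\kk H .
\end{equation}

\emph{The form $q$ is non-degenerate.} Otherwise we may take $W_3=x^2z$, and then $H\in\fm^4$. Every element of $J^G$ is the derivative of $W$ along an invariant vector field. Such a field vanishes at the origin, so the cubic part of this derivative is divisible by $x$. The invariant monomial $y^2z$ then contradicts \eqref{eq:socle}. We may therefore take $W_3=xyz$.

\emph{Removing mixed terms.} Call a monomial \emph{mixed} if it involves at least two variables. An invariant term $xy\mu$ of degree $N\geq4$ is removed, up to terms of higher degree, by the equivariant substitution $z\mapsto z-\mu$. The other mixed terms are treated in the same way. Working degree by degree, we reach
\[
W=xyz+F_1(x)+F_2(y)+F_3(z).
\]
The exponents occurring in each $F_i$ are multiples of $n$, and $F_i\neq0$ because the critical point is isolated.

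\emph{Each $F_i$ has order exactly $n$.} The ring $\overline R=R/(xy,yz,zx,F_1',F_2',F_3')$ is a quotient of $\Jac$ with three-dimensional socle. It is thus a proper quotient, so $H$ maps to zero in it. By \eqref{eq:socle}, the elements $x^n,y^n,z^n$ vanish in $\overline R$. Hence each $F_i$ has order at most $n+1$, and so exactly $n$.

\emph{Removing the remaining terms.} Suppose that $W=xyz+\alpha_1x^n+\alpha_2y^n+\alpha_3z^n$ modulo $\fm^N$, where $N>n$ and each $\alpha_i\neq 0$. If $n$ divides $N$, put $u=1+cx^{N-n}$. The substitution $(x,y)\mapsto(xu,y/u)$ changes $W$ by
\[
nc\,(\alpha_1x^N-\alpha_2x^{N-n}y^n)\pmod{\fm^{N+1}}.
\]
So pure powers of degree $N$ can be exchanged for mixed terms, which are then removed as before. These substitutions tend to the identity as $N\to\infty$. After passing to the limit and scaling the coordinates, we have
\[
W=c\,(xyz+x^n+y^n+z^n),\qquad c\in\kk^\times .
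\]

Finally, rescaling the $A_\infty$ structure by $\epsilon$ replaces $W(v)$ by $\epsilon^{-2}W(\epsilon v)$, which is linearly equivalent to $\epsilon^{-2}W$. So we may take $c=1$. As the $L_i$ split-generate, this determines $\cC$.
\end{proof}

\section{Moduli spaces, quantum cohomology, and Fukaya categories}\label{sec:background}

\subsection{Dehn twists and quantum cohomology}

Regard $M_g$ as the moduli space of flat connections on the once-punctured surface $\Sigma_{g,1}$ with holonomy $-1$ around the puncture. The group $\widehat\Gamma_g$ consists of isotopy classes of automorphisms of the nontrivial $SO(3)$-bundle over $\Sigma_g$ that cover orientation-preserving diffeomorphisms. It is a quotient of $\Mod(\Sigma_{g,1})$, which is generated by Dehn twists $t_\gamma$ along non-separating curves \cite{FM}.

Let $\gamma_0$ be the curve with holonomy $A_1$. The locus $C=\{A_1=-1\}\subset M_g$ is coisotropic, and forgetting $B_1$ defines a fibration
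\[
\varpi:C\to M_{g-1}
\]
with fiber $SU(2)=S^3$. It is associated, through the conjugation action, to the natural principal $SO(3)$-bundle over $M_{g-1}$. Up to Hamiltonian isotopy, $t_{\gamma_0}$ acts on $M_g$ as the fibered Dehn twist along $C$. This result goes back to Callahan and Seidel; see \cite[\S3]{WW3}. We fix the handedness of Dehn twists on the surface by this property.

For $g\geq2$, the group $H^2(M_g;\Z)$ is infinite cyclic and $c_1$ is twice a generator. We set the quantum parameter equal to $1$, so that $QH(M_g)$ is a $\Z/2$-graded $\kk$-algebra.

\begin{theorem}[Mu\~noz {\cite{Mu1,Mu2}, \cite[\S3]{Mu3}}]\label{thm:munoz}
The ring $QH(M_g)$ is a product of local rings $H_r$, indexed by $|r|\leq g-1$. The eigenvalue of $c_1$ on $H_r$ is $8r$ if $g-1-r$ is even, and $8r\sqrt{-1}$ otherwise. As a $\Z/2$-graded vector space, $H_r$ is isomorphic to $H^*({\rm Sym}^{g-1-|r|}\Sigma_g;\kk)$.
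\end{theorem}

Twisting by a background class in $H^2(M_g;\Z/2)$ at most changes the sign of the quantum parameter, which has degree $4$. It therefore multiplies the eigenvalues of $c_1$ by a fourth root of unity and preserves their multiplicities.

\subsection{Fukaya categories and Lagrangian correspondences}

Every symplectic manifold $N$ in this subsection is a product of copies of the spaces $M_h$ and $M_h^-$, where the minus sign reverses the symplectic form, and comes with a background class. The objects of $\cF(N;\mu)$ are closed, oriented, relatively spin, monotone Lagrangians, with rank one local systems, whose disk potential is $\mu$.

A simply connected Lagrangian in $N$ is monotone and has Maslov numbers divisible by $4$. If it is relatively spin, it determines an object of $\cF(N;0)$ up to shift. We write $\gr(\phi)$ for the graph of a symplectomorphism and $\Delta_N$ for the diagonal. We use the following standard results.

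\begin{enumerate}
\item[(F1)] \cite[\S2]{Sh}. The category $D^\pi\cF(N;\mu)$ has a trace of parity $\frac12\dim N$. The even part of $QH(N)$ acts centrally on its cohomology, so an idempotent $e$ splits off an orthogonal summand; we write $eY$ for the projection of an object $Y$. The class $c_1(N)$ acts on each Lagrangian as $\mu$. Also, $\End(\Delta_N)\cong QH(N)$.

\item[(F2)] \cite{WW1,WW2}. Quilted Floer cohomology, with its actions of quantum cohomology, is invariant under embedded composition. For a simply connected, relatively spin correspondence $K\subset N_0^-\times N_1$, the assignment $L\mapsto K\circ L$ is a linear functor of cohomology categories, on those $L$ for which the composition is embedded.

\item[(F3)] \cite{MWW}, \cite[\S7]{AbS}, \cite[\S3]{Sm}. There is an $A_\infty$ functor from $\cF(N_0^-\times N_1;0)$ to bimodules over $\cF(N_0;\mu)$ and $\cF(N_1;\mu)$, compatible with the actions of quantum cohomology. It sends $\gr(\phi)$ to the bimodule $\hom(-,\phi\,-)$. It sends a product of two objects to the tensor product of their Yoneda modules, and it is cohomologically fully faithful on such products.

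\item[(F4)] \cite[Theorem 1.4]{WW3}. Let $\tau$ be the fibered Dehn twist along a simply connected, spherically fibered coisotropic of codimension at least $2$ in $N$. Suppose that the associated correspondence $K$ from the base to $N$ is relatively spin. For each simply connected object $L$ there is an exact triangle, up to shifts,
\[
K\circ K^t\circ L\to L\to\tau(L).
\]
We only use this when the compositions are embedded.
\end{enumerate}

Suppose that classes in $H^2(N_0)$ and $H^2(N_1)$ have the same pullback to the correspondence $K$ in (F2). Their difference acts as zero on $\End(K)$, because $K$ bounds no disks of Maslov index $2$. So the functor intertwines their actions. This applies in particular to the first Chern classes.

From now on, $Y\simeq Y'$ for objects means that they are isomorphic up to shift.

\begin{lemma}\label{lem:schur}
In a category with a trace, suppose that $\End(Y)=\kk$ and $\Hom(Y,Y')\neq0$. Then $Y$ is a summand of a shift of $Y'$. If also $\End(Y')=\kk$, then $Y\simeq Y'$.
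\end{lemma}

\begin{proof}
Given a nonzero homogeneous $u:Y\to Y'$, there is a $v$ with $\tr(vu)\neq0$. Then $vu$ is a nonzero scalar.
\end{proof}

\section{Spherical objects from compression bodies}\label{sec:spherical}

Fix $g\geq3$, and write
\[
M=M_g,\qquad B=M_{g-1},\qquad X=B^-\times M .
\]
Give $M$ the trivial background class, and give $B$ the second Stiefel--Whitney class of its natural $SO(3)$-bundle. Since $B$ is spin,
\[
K=\{(\varpi(m),m)\mid m\in C\}\subset X
\]
is a simply connected, relatively spin Lagrangian. Symplectomorphisms of $M$ act on $X$ through the second factor.

By Theorem \ref{thm:munoz}, $c_1(B)$ has two eigenvalues $\pm\lambda$ of modulus $8(g-2)$. Let $e_B\in QH(B)$ and $e_M\in QH(M)$ be the idempotents of the generalized $\lambda$-eigenspaces of $c_1(B)$ and $c_1(M)$. Then
\[
e_BQH(B)=\kk .
\]
We identify the even parts of $QH(N^-)$ and $QH(N)$. Put $e=e_B\otimes e_M$, and let
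\[
\cC\subset D^\pi\cF(X;0)
\]
be the corresponding summand. It has an odd trace, because $\frac12\dim X=6g-9$.

One polynomial expresses both $e_B$ in terms of $c_1(B)$ and $e_M$ in terms of $c_1(M)$. Hence $e$ and $e_B\otimes 1$ act in the same way on $K$, and composition with $K$ intertwines $e_B$ with $e_M$.

\subsection{Objects associated to curves}

For a non-separating curve $\gamma\subset\Sigma_{g,1}$, choose $f\in\Mod(\Sigma_{g,1})$ with $f(\gamma_0)=\gamma$, and set
\[
K_\gamma=f(K),\qquad S_\gamma=eK_\gamma\in\cC .
\]

\begin{lemma}\label{lem:welldef}
Up to isomorphism and shift, $S_\gamma$ does not depend on $f$. In particular, $f(S_\gamma)\simeq S_{f(\gamma)}$ for all $f\in\Mod(\Sigma_{g,1})$.
\end{lemma}

\begin{proof}
We first show that $e_B\gr(\psi)\simeq e_B\Delta_B$ for every $\psi\in\widehat\Gamma_{g-1}$. The elements with this property form a subgroup, so we may assume that $\psi$ is a non-separating Dehn twist. Let $K'\subset M_{g-2}^-\times B$ be the associated correspondence. As $H^2(K';\Z/2)=H^2(M_{g-2};\Z/2)$, it is relatively spin for a suitable background class on $M_{g-2}$.

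By (F4), there is a morphism $\Delta_B\to\gr(\psi)$ whose cone is, up to shift, the image of $\Delta_{M_{g-2}}$ under $K'\times K'$. On this image, $c_1(B)$ satisfies the minimal polynomial of $c_1(M_{g-2})$. The roots of that polynomial have modulus at most $8(g-3)$. So $e_B$ annihilates the cone, which proves the claim.

Now suppose that $f$ preserves $\gamma_0$. Then it preserves $C$ and covers the element $\psi\in\widehat\Gamma_{g-1}$ that it induces on the surgered surface. The correspondence $\Delta_B\times K$ from $B^-\times B$ to $X$ takes $\Delta_B$ to $K$, and takes $\gr(\psi)$ to $f(K)$. By (F2), $ef(K)\simeq eK$.
\end{proof}

\begin{lemma}\label{lem:once}
If $\gamma$ and $\delta$ meet transversely in one point, then $\dim\Hom(S_\gamma,S_\delta)=1$.
\end{lemma}

\begin{proof}
We may take $\gamma$ and $\delta$ to be the curves with holonomies $A_1$ and $B_1$, and define $K_\delta$ by a mapping class supported in the first handle. The coisotropics $\{A_1=-1\}$ and $\{B_1=-1\}$ meet transversely in a copy of $B$, on which both projections are the identity. So $K_\delta^t\circ K_\gamma=\Delta_B$ is an embedded composition. By (F2), $\Hom(K_\gamma,K_\delta)\cong QH(B)$ as a $QH(B)$-module, up to shift. Now apply $e_B$.
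\end{proof}

In particular $e_M\neq0$. By Theorem \ref{thm:munoz}, $\lambda=\pm8(g-2)\sqrt{-1}$, and
\begin{equation}\label{eq:diag}
\End(e\Delta_X)\cong eQH(X)\cong e_MQH(M)
\end{equation}
is a local ring whose even part has dimension $2$ and whose odd part has dimension $2g$.

\subsection{Dehn twists act as spherical twists}

For summands $Y,Y'$ of Lagrangians in $X$, write $Y\boxtimes Y'$ for the corresponding summand of the product Lagrangian in $X^-\times X$. We continue to write $e$ for the idempotent $e\otimes e$.

\begin{prop}\label{prop:triangle}
For each non-separating $\gamma$ there is an exact triangle, up to shifts,
\begin{equation}\label{eq:triangle}
S_\gamma\boxtimes S_\gamma\to e\Delta_X\to e\gr(t_\gamma)
\end{equation}
in $D^\pi\cF(X^-\times X;0)$.
\end{prop}

\begin{proof}
We may assume that $\gamma=\gamma_0$. Apply (F4) to $\Delta_X$ and the coisotropic $X^-\times B^-\times C$. This gives a triangle $Z\to\Delta_X\to\gr(t_\gamma)$, where
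\[
Z=\{(b,m,b,m')\mid b\in B,\ \ m,m'\in C,\ \ \varpi(m)=\varpi(m')\}.
\]
We must show that $eZ\simeq S_\gamma\boxtimes S_\gamma$. In $B\times B^-\times B^-\times B$, consider the Lagrangians
\[
D=\{b_1=b_3,\ b_2=b_4\},\qquad D'=\{b_1=b_2,\ b_3=b_4\},
\]
and the idempotent $e'=e_B^{\otimes4}$. Both $e'D$ and $e'D'$ have endomorphism ring $(e_BQH(B))^{\otimes2}=\kk$. The space $\Hom(D,D')$ is the quilted Floer cohomology of a cyclic sequence of four diagonals. It is therefore $QH(B)$, with each of the four factors acting by multiplication. Hence $\Hom(e'D,e'D')\neq0$, and $e'D\simeq e'D'$ by Lemma \ref{lem:schur}.

The correspondence $\Delta_B\times K\times\Delta_B\times K$ takes $D$ to $Z$ and $D'$ to $K\times K$, both by embedded composition. It intertwines $e'$ with $e$. The result follows from (F2).
\end{proof}

By (F3), for all $Y,Y'\in\cC$ we obtain an exact triangle of vector spaces
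\begin{equation}\label{eq:les}
\Hom(S_\gamma,Y')\otimes\Hom(Y,S_\gamma)\to\Hom(Y,Y')\to\Hom(Y,t_\gamma Y').
\end{equation}

\begin{prop}\label{prop:spherical}
Let $\gamma$ and $\delta$ be non-separating curves.
\begin{enumerate}
\item[(i)] $\End(S_\gamma)\cong H^*(S^1;\kk)$ as a graded algebra.
\item[(ii)] If $\gamma$ and $\delta$ are disjoint and have connected complement, then $\Hom(S_\gamma,S_\delta)=0$.
\item[(iii)] For every $Y\in\cC$, the object $t_\gamma Y$ is, up to shift, the spherical twist of $Y$ along $S_\gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Choose a curve $\gamma'$ meeting $\gamma$ once, and apply \eqref{eq:les} for $t_{\gamma'}$ with $Y=Y'=S_\gamma$. The curve $t_{\gamma'}(\gamma)$ also meets $\gamma$ once, so both outer terms are one-dimensional by Lemmas \ref{lem:welldef} and \ref{lem:once}. As $S_\gamma\neq0$, we get $\dim\End(S_\gamma)=2$. By duality, the second generator is odd. It annihilates the one-dimensional module $\Hom(S_\gamma,S_{\gamma'})$, so its square, which is a scalar, vanishes.

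(ii) The group $\Mod(\Sigma_{g,1})$ acts transitively on such ordered pairs, so $r=\dim\Hom(S_\gamma,S_\delta)$ is the same for all of them. Choose a curve $\delta'$ that meets $\delta$ once and forms such a pair with $\gamma$. Take $Y=S_{\delta'}$ and $Y'=S_\delta$ in \eqref{eq:les}. The three terms have dimensions $r^2$, $1$ and $1$. Thus $r^2$ is $0$ or $2$, and so $r=0$.

(iii) By (F3) and the Yoneda lemma, the first map in \eqref{eq:triangle} corresponds to a homogeneous element $w\in\End(S_\gamma)$. Then $t_\gamma Y$ is the cone of the map $\Hom(S_\gamma,Y)\otimes S_\gamma\to Y$ obtained by composing $1\otimes w$ with evaluation. If $w$ is a nonzero scalar, this cone is the spherical twist. Otherwise $w$ is a multiple of the odd generator. For $Y=S_\gamma$ the cone is then a sum of shifts of the nonzero objects $S_\gamma$ and $\Cone(w)$. This is impossible, since $t_\gamma S_\gamma$ is indecomposable.
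\end{proof}

\subsection{Resolving the diagonal}

Place the puncture over $\infty$, so that the curves $c_i$ of \eqref{eq:cycle} lie in $\Sigma_{g,1}$. The following proof adapts \cite[\S3]{Sm}.

\begin{prop}\label{prop:generate}
The objects $S_{c_1},\dots,S_{c_{2g}}$ split-generate $\cC$, and $HH^*(\cC)\cong e_MQH(M)$.
\end{prop}

\begin{proof}
The chain relation $(t_{c_1}\cdots t_{c_{2g}})^{4g+2}=1$ holds in $\Mod(\Sigma_{g,1})$ \cite{FM}. Write it as $\tau_m\cdots\tau_1=1$, and set $\phi_k=\tau_k\cdots\tau_1$. If $\tau_k=t_{c_i}$, then applying $\phi_{k-1}^{-1}\times1$ to \eqref{eq:triangle} gives a triangle
\begin{equation}\label{eq:step}
(\phi_{k-1}^{-1}S_{c_i})\boxtimes S_{c_i}\to e\gr(\phi_{k-1})\to e\gr(\phi_k).
\end{equation}
The second maps in these triangles compose to a homogeneous element $\nu\in\End(e\Delta_X)$.

If $\nu$ were invertible, the triangle with $k=1$ would split, and $e\gr(\tau_1)$ would be a sum of two nonzero objects. But its endomorphism ring is isomorphic to the local ring \eqref{eq:diag}. So $\nu$ is not invertible, and hence $\nu^r=0$ for some $r$. It follows that $e\Delta_X$ is a summand of $\Cone(\nu^r)$, which is an iterated extension of the product objects in \eqref{eq:step}.

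The functor (F3) is fully faithful on the subcategory split-generated by products, and it sends $e\Delta_X$ to the diagonal bimodule of $\cC$. Therefore $HH^*(\cC)\cong\End(e\Delta_X)$. Tensoring the resolution of the diagonal bimodule with any $Y\in\cC$ shows that $Y$ is split-generated by the objects $\Hom(\phi_{k-1}^{-1}S_{c_i},Y)\otimes S_{c_i}$.
\end{proof}

\begin{theorem}\label{thm:product}
The category $\cC$ is quasi-equivalent to a rescaling of $D^\pi\cF(\Sigma_g)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:once} and Proposition \ref{prop:spherical}, the objects $S_{c_i}$ form a cycle of length $2g+1$. Proposition \ref{prop:generate} and \eqref{eq:diag} supply the other hypotheses of Theorem \ref{thm:recog}.
\end{proof}

\begin{remark}
All the Lagrangians constructed in this section are simply connected. The section remains valid if only such Lagrangians are admitted as objects, and that version suffices for Theorems \ref{thm:retract} and \ref{thm:int}. Disks of Maslov index $2$ are needed only for Theorem \ref{thm:fukaya}.
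\end{remark}

\section{The Fukaya category and the symplectic mapping class group of $M_g$}\label{sec:proofs}

\subsection{Removing the auxiliary factor}

Belmans, Galkin and Mukhopadhyay \cite{BGM1} construct a monotone Lagrangian torus in $M_h$, for each $h\geq2$, whose disk potential is a graph potential. Such a potential is a sum of $8h-8$ Laurent monomials whose exponents add up to zero and span a lattice of full rank. The trivial local system is therefore a non-degenerate critical point, with critical value $8h-8$. Let $T\subset B$ be such a torus.

\begin{proof}[Proof of Theorem \ref{thm:fukaya}]
The background class of $B$ changes the disk counts of $T$ by a character $\chi:H_2(B,T)\to\{\pm1\}$. Choose $\iota$ so that $\iota^2$ is the value of $\chi$ on a generator of $H_2(B)$. That generator has Maslov index $\pm4$. Hence the character $u\mapsto\chi(u)\,\iota^{{\rm Maslov}(u)/2}$ is trivial on $H_2(B)$, and defines a local system on $T$. This local system is a non-degenerate critical point of the twisted potential, with critical value $8(g-2)\iota$.

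The endomorphism algebra of the resulting object is quasi-isomorphic to $Cl_{3g-6}$; see \cite[\S4 and \S6]{Sh}. In particular the object is nonzero, so the critical value is an eigenvalue of $c_1(B)$ by (F1). After changing the sign of $\iota$ if necessary, we have $T\in\cF(B;\lambda)$.

For $L\in\cF(M;\lambda)$, the product $T\times L$ lies in $\cC$. By (F3), the full subcategory on these products is quasi-equivalent to $\cF(M;\lambda)\otimes Cl_{3g-6}$. We claim that it split-generates $\cC$.

Since $\Hom(e_B\Delta_B,T\times T)\cong\End(T)\neq0$, Lemma \ref{lem:schur} shows that $e_B\Delta_B$ is a summand of a shift of $T\times T$. Applying the correspondence $\Delta_B\times K_\gamma$, we find that $S_\gamma$ is a summand of a shift of $T\times(K_\gamma\circ T)$. The claim now follows from Proposition \ref{prop:generate}.

As $Cl_{3g-6}$ is Morita equivalent to $Cl_g$, the result follows from Theorem \ref{thm:product}. Either sign of $\lambda$ could be chosen in \S\ref{sec:spherical}.
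\end{proof}

\subsection{From symplectomorphisms to mapping classes}

\begin{theorem}[Auroux--Smith {\cite[Theorem 1.1, Corollary 1.2]{AS}}]\label{thm:AS}
An object of $D^\pi\cF(\Sigma_g)$ with endomorphism algebra $H^*(S^1;\kk)$ and nonzero Chern character is isomorphic to a non-separating simple closed curve with a rank one local system. Autoequivalences act on the isotopy classes of these curves through a homomorphism to $\Mod(\Sigma_g)$.
\end{theorem}

We call this curve the \emph{support} of the object. Two further facts from \cite[\S2]{AS} are used. First, the spherical twist along such an object acts on supports as the Dehn twist along its own support. Second, if two supports have nonzero algebraic intersection number, then the dimension of $\Hom$ is their geometric intersection number.

\begin{proof}[Proof of Theorem \ref{thm:retract}]
A symplectomorphism of $M$ preserves $c_1$, and so acts on $\cC$. Since $M$ is simply connected, symplectic isotopies are Hamiltonian, and we obtain a homomorphism from $\pi_0\Symp(M)$ to the autoequivalence group of $\cC$. Theorems \ref{thm:product} and \ref{thm:AS} then give a homomorphism $\Theta:\pi_0\Symp(M)\to\Mod(\Sigma_g)$. We show that it has the required property after conjugation by a diffeomorphism of $\Sigma_g$.

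By Lemma \ref{lem:once}, each $S_\gamma$ has Euler pairing $\pm1$ with some object. Its Chern character is therefore nonzero, and it has a support $\gamma'$. By Proposition \ref{prop:spherical}(iii), $\Theta\rho_g(t_\gamma)$ acts on non-separating curves as a Dehn twist along $\gamma'$. For $g\geq3$, a mapping class is determined by this action. Hence
\begin{equation}\label{eq:twists}
\Theta\rho_g(t_\gamma)=t_{\gamma'}^{\pm1},
\end{equation}
where the sign depends only on orientation conventions, and not on $\gamma$.

The Humphries curves are $c_1,\dots,c_{2g}$, together with a curve $c$ that meets $c_4$ once and misses the others. The twists along them generate $\Mod(\Sigma_{g,1})$ \cite{FM}. If two Humphries curves meet once, then so do the corresponding supports, by Lemma \ref{lem:once}. If two of them, $\gamma$ and $\delta$, are disjoint, then $t_\gamma S_\delta\simeq S_\delta$. So $t_{\gamma'}$ fixes $\delta'$, which means that $i(\gamma',\delta')=0$. The supports thus have the intersection pattern of the Humphries curves. They are pairwise non-isotopic, since no two Humphries curves meet the same set of the others.

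All chains of length $2g$ in $\Sigma_g$ are related by diffeomorphisms, so after conjugating we may assume that $c_i'=c_i$ for $1\leq i\leq 2g$. The complement of the chain is a disk. Hence $c'$ is determined by which of the two arcs of $c_4\smallsetminus(c_3\cup c_5)$ it crosses. The hyperelliptic involution preserves each $c_i$ and exchanges these arcs, so we may also assume that $c'=c$. Finally, there is a reflection preserving every Humphries curve, so we may take the sign in \eqref{eq:twists} to be positive. Then $\Theta\circ\rho_g$ agrees with the projection \eqref{eq:ext} on a generating set.
\end{proof}

This also gives a proof that $\rho_g$ is injective for $g\geq3$. The kernel lies in $H^1(\Sigma_g;\Z/2)$, and each nonzero element of that group moves some $K_\gamma$ off itself, whereas $S_\gamma\neq0$.

\begin{proof}[Proof of Corollary \ref{cor:group}]
For (i), $\Theta$ is Lipschitz on any finitely generated subgroup, and $\widehat\Gamma_g\to\Mod(\Sigma_g)$ is a quasi-isometry. Item (ii) follows by applying $\Theta$. For (iii), the group $\widehat\Gamma_g$ acts on $M_g$ by symplectomorphisms, and the composite
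\[
B\widehat\Gamma_g\to B\Symp(M_g)\to B\Mod(\Sigma_g)
\]
is an isomorphism on rational cohomology because the kernel in \eqref{eq:ext} is finite. For (iv), pull back the quasimorphisms of Bestvina and Fujiwara \cite{BF} along the surjection $\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:int}]
Write $\gamma=f(c_1)$ with $f\in\Mod(\Sigma_{g,1})$. Then $S_\gamma\simeq f(S_{c_1})$ has support $\Theta\rho_g(f)(c_1)=\gamma$. Likewise $S_\delta$ has support $\delta$, and $\phi(S_\gamma)$ has support $\Theta(\phi)\gamma$.

Two homologically independent curves can be put in minimal position by Hamiltonian isotopies. To do so, first use smooth isotopies, and then move both curves by one symplectic isotopy whose flux cancels the two areas swept out. In minimal position there are no bigons, so
\[
\dim\Hom\big(\phi(S_\gamma),S_\delta\big)=i\big(\Theta(\phi)\gamma,\delta\big).
\]
This space is a summand of the Floer cohomology of $(1\times\phi)K_\gamma$ and $K_\delta$, whose dimension is a lower bound for $\mathfrak n$.
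\end{proof}

\end{document}
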